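\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\ty}{\tilde y}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Steady mixing layer and the third boundary condition]{The steady laminar mixing layer for 2-d Navier-Stokes equations and its third boundary condition}
\author{Claude}
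\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the mixing of two parallel streams for the stationary incompressible Navier-Stokes equations in a half-plane. Boundary layer theory describes this flow by Lock's self-similar profile, but leaves the position of the profile undetermined. The missing ``third boundary condition'' was proposed by von K\'arm\'an and Ting, and its derivation was disputed by Klemp and Acrivos. We construct the Navier-Stokes flow globally downstream, for any positive velocity ratio and large inflow Reynolds number. The inflow profile need not be monotone or close to self-similar. The flow converges to one translate of Lock's profile, which we identify. For parallel inflow it is the one selected by the von K\'arm\'an-Ting condition. Every other translate is attained by adding an arbitrarily small transverse inflow, supported arbitrarily far away. We also obtain every uniformly positive shear flow of bounded variation, including vortex sheets of any strength, as a steady inviscid limit. The proof uses the height of the streamlines as unknown, together with a weighted energy estimate that needs no smallness of the velocity jump.
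\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The model and problem}
Consider the stationary Navier-Stokes equations in the half-plane $\Pi=(0,\infty)\times\R$, with prescribed inflow:
\begin{equation}\label{NS}
\begin{cases}
\mathbf u\cdot\nabla\mathbf u+\nabla p=\nu\Delta\mathbf u,\qquad \dv\mathbf u=0,\qquad (x,y)\in\Pi,\\
\mathbf u(0,y)=(u_0(y),v_0(y)).
\end{cases}
\end{equation}
Here $\mathbf u=(u,v)=(\psi_y,-\psi_x)$ is the velocity, $\psi$ is the stream function with $\psi(0,0)=0$, $p$ is the pressure, and $\nu>0$ is the viscosity. The inflow consists of two streams, that is, $(u_0,v_0)\to(u_\pm,0)$ as $y\to\pm\infty$, with $u_\pm>0$.

For $\nu=0$ the streams can slide past each other along a vortex sheet. For $\nu>0$ they mix in a layer of width $\sqrt{\nu x}$. Boundary layer theory predicts that $\psi\approx\sqrt{\nu x}\,f(y/\sqrt{\nu x})$ far downstream, where
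\begin{equation}\label{Lock}
f'''+\tfrac12ff''=0,\qquad f'(\pm\infty)=u_\pm ;
\end{equation}
see Lessen \cite{Le} and Lock \cite{Lo}. This is a third-order equation with only two boundary conditions, and every translate of a solution is a solution. The position of the layer is therefore undetermined at the order of its own width. The transverse velocities at the two edges of the layer are $V_\pm\sqrt{\nu/x}$, where
\begin{equation}\label{Vpm}
V_\pm=\lim_{\xi\to\pm\infty}\tfrac12\big(\xi f'(\xi)-f(\xi)\big).
\end{equation}
The traditional \emph{third boundary condition} is
\begin{equation}\label{Ting}
u_+V_++u_-V_-=0 .
\end{equation}

We ask whether \eqref{NS} has a solution of this kind on the whole half-plane, and which translate of $f$ it selects. Both questions are answered below when the Reynolds number based on the thickness of the inflow profile is large. The selection rule is
\[
u_+V_++u_-V_-=\sqrt2\,(u_+\sigma_++u_-\sigma_-),\qquad \sigma_\pm=\lim_{y\to\pm\infty}|y/\nu|^{1/2}v_0(y).
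\]

\subsection{Literature review}
In 1921, von K\'arm\'an \cite{vK} suggested that no net transverse force acts on the layer, which leads to \eqref{Ting}. In 1959, Ting \cite{T} obtained the same condition by matching the pressure across the layer at higher order. In 1972, Klemp-Acrivos \cite{KA} argued that for two semi-infinite subsonic streams this matching cannot fix the position, and that the indeterminacy is intrinsic. Alston-Cohen \cite{AC} later argued again in favor of \eqref{Ting}. An account of the controversy is given in \cite[Section 2]{BMGN}. These works are formal.

The rigorous theory of steady boundary layers concerns layers attached to a wall. Guo-Nguyen \cite{GN} justified the Prandtl expansion over a short moving plate. For a no-slip wall we refer to G\'erard-Varet-Maekawa \cite{GM}, Guo-Iyer \cite{GI} and Gao-Zhang \cite{GZ}, and for smooth shear flows in a channel to Iyer-Zhou \cite{IZ}. Two results which are global in $x$ are closest to ours. Iyer \cite{I} treated a moving plate whose speed is close to that of the outer flow, and Iyer-Masmoudi \cite{IM} treated a no-slip plate near the Blasius profile. In all these problems the wall supplies the third boundary condition.

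Steady Euler flows with vortex sheets were constructed in \cite{BP,CHWX}, among others. For unsteady flows the inviscid limit to a vortex sheet meets the Kelvin-Helmholtz instability; see \cite{Su} for a conditional result and further references. We know of no earlier rigorous construction of the steady mixing layer for \eqref{NS}, and of no rigorous derivation of a third boundary condition.

With $x$ in the role of time, the mixing layer is a steady counterpart of the viscous contact wave of gas dynamics. The stability of weak contact waves was proved by Huang-Matsumura-Xin \cite{HMX} and Huang-Xin-Yang \cite{HXY}, and in three-dimensional Eulerian coordinates by Duan-Huang-Li-Xu \cite{DHLX}. The present problem is elliptic in $x$, and the wave is not weak.

\subsection{Difficulties and strategy}
\begin{flushleft}\textbf{Difficulties:}\end{flushleft}
\begin{itemize}
\item The layer is free. The flow that it induces displaces it by a distance comparable to its width. In the variables $(x,y)$ this changes $u$ by a quantity of order one.
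\item The jump is large. The linearized equations have coefficients of size $x^{-1/2}$ and $x^{-1}$, which are neither small nor integrable in $x$, and which give terms without a sign.
\item The energy estimate does not see the position. It bounds the displacement only by a power of $x$ larger than $x^{1/2}$.
\end{itemize}

\begin{flushleft}\textbf{Strategies:}\end{flushleft}
\begin{itemize}
\item An integrated unknown.

We write the full Navier-Stokes system in the von Mises variables $(x,\psi)$, which are classical for the Prandtl equation \cite{OS}. The unknown is the height of the streamlines, an anti-derivative of $1/u$. Only its derivatives enter the equation, so large displacements do no harm. As in \cite{HMX,HXY}, the lower-order energy may grow while the higher-order energy decays. A transformation of integrated unknowns is also used against slowly decaying coefficients in \cite{DHLX}. At the linear level our unknown is the quotient used in \cite{GI,GZ,IM}.

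\item A weight for large jumps.

In these variables the Prandtl layer $U$ solves a porous medium equation. Scaling gives the solution $K=U+xU_x$ of the linearized equation (compare \cite{BC}), and the Aronson-B\'enilan estimate \cite{AB} bounds $K$ from below. The weight $1/K$ then gives an exact dissipation identity, of the relative entropy type in \cite{MMP}. A nonlocal correction turns this weight into an admissible multiplier for the Navier-Stokes system. We close the estimate with the positivity argument of \cite{GN}, weighted in $x$ as in \cite{I}.

\item A duality argument for the position.

We test the equation with an explicit function which is even across the layer. This suppresses the contribution of the layer itself and links the displacement directly to the inflow.
\end{itemize}

Section 2 contains the ansatz and the main theorems. Existence and the inviscid limit are proved in Section 3, and the third boundary condition in Section 4.

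\section{Construction of ansatz and main theorems}

Measuring lengths in units of $\nu$, we take $\nu=1$, except in Corollary \ref{cor-inv}. Fix $N\ge1$ and $0<\mu<\frac16$. Let $\lambda\ge1$ be the thickness of the inflow profile; it plays the role of a Reynolds number. We assume that the data are smooth and that
\begin{gather}
N^{-1}\le u_0\le N,\qquad \|u_0^{(k)}\|_{L^1(\R)}\le N\lambda^{1-k}\quad(1\le k\le8),\label{H1}\\
v_0=u_0\,S(\psi_0),\qquad |S^{(k)}(z)|\le N(\lambda^2+|z|)^{-\frac12-k}\quad(0\le k\le3),\label{H2}
\end{gather}
where $\psi_0(y)=\int_0^yu_0$. The basic example is $u_0(y)=\hat u(y/\lambda)$, $v_0=0$, where $\hat u$ is any smooth positive function with compactly supported derivative.

Throughout, $X=x+\lambda^2$. In Sections 2 and 3 the positive constants $C,c$ depend only on $N$ and $\mu$.

\subsection{The equation for the streamlines}
When $u>0$, let $y=\eta(x,z)$ be the streamline $\psi=z$. From now on $\p_x$, $\p_z$, $\nabla$ and $\dv$ refer to the variables $(x,z)\in\Pi$, and $\|\cdot\|_p$ is the norm of $L^p(\R_z)$ at fixed $x$. We have $\nabla\eta=(v/u,1/u)$.

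For any vector field $a=(s,\tau)$ with $\tau>0$, not necessarily a gradient, put
\[
u=\frac1\tau,\qquad v=\frac s\tau,\qquad E=\frac{u^2+v^2}2,\qquad \Omega=E_z-v_x,
\]
and
\begin{equation}\label{F}
\cF[a]=\big(v_x+\tau\Omega_x-s\Omega_z,\ \ -E_x-s\Omega_x+(1+s^2)u\,\Omega_z\big).
\end{equation}
Let $\eta_0$ be the inverse function of $\psi_0$.

\begin{Lem}\label{lem-vM}
Let $\eta\in H^3_{loc}(\overline\Pi)$, with $\nabla\eta$ bounded and $\inf\eta_z>0$. Define $\psi$ by $\psi(x,\eta(x,z))=z$. Then $\psi$ is the stream function of a smooth solution of \eqref{NS} if and only if
\begin{equation}\label{eq-eta}
\dv\cF[\nabla\eta]=0\ \text{ in }\Pi,\qquad \eta(0,\cdot)=\eta_0,\qquad \eta_x(0,\cdot)=S .
\end{equation}
\end{Lem}

\begin{proof}
The change of variables is bi-Lipschitz, and the Eulerian derivatives are $\p_x^e=\p_x-v\p_z$ and $\p_y=u\p_z$. Hence $\Omega=\p_yu-\p_x^ev$. With $H=p+E$, the momentum equations read
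\[
\p_x^eH=-v\Omega+\p_y\Omega,\qquad \p_yH=u\Omega-\p_x^e\Omega .
\]
They are equivalent to
\[
H_x=(1+s^2)u\,\Omega_z-s\Omega_x,\qquad H_z=\Omega-\tau\Omega_x+s\Omega_z,
\]
that is, to $(p_x,p_z)=(\cF_2,-\cF_1)$. A function $p\in H^1_{loc}$ with this gradient exists exactly when $\dv\cF=0$. The boundary conditions in \eqref{NS} and \eqref{eq-eta} correspond to each other. Finally, an $H^1_{loc}$ solution of \eqref{NS} with smooth data is smooth \cite[Chapter IX]{Ga}.
\end{proof}

\subsection{The Prandtl layer and a positive weight}
Put $U_0=u_0\circ\eta_0$, so that $\eta_0'=1/U_0$. By \eqref{H1} and the chain rule,
\begin{equation}\label{U0}
N^{-1}\le U_0\le N,\qquad \|U_0^{(k)}\|_1\le C\lambda^{1-k}\quad(1\le k\le 8).
\end{equation}
The Prandtl layer is the bounded solution of
\begin{equation}\label{PME}
U_x=(UU_z)_z,\qquad U(0,\cdot)=U_0 .
\end{equation}
We use the comparison principle and the $L^1$ contraction property of this equation \cite{V}.

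\begin{Lem}\label{lem-U}
Under \eqref{U0}, one has $N^{-1}\le U\le N$ and
\begin{equation}\label{Udecay}
\|\p_x^j\p_z^kU\|_p\le CX^{-j-\frac k2+\frac1{2p}},\qquad 1\le 2j+k\le6,\quad 1\le p\le\infty .
\end{equation}
Moreover, $K=U+xU_x$ satisfies
\begin{equation}\label{K}
K_x=(UK)_{zz},\qquad \tfrac23U\le K\le C .
\end{equation}
\end{Lem}

\begin{proof}
The scaling $(x,z)\mapsto(x/\lambda^2,z/\lambda)$ reduces the lemma to $\lambda=1$. The bounds on $U$ follow by comparison, so \eqref{PME} is uniformly parabolic. The H\"older and Schauder estimates \cite[Chapters III--V]{LSU} give \eqref{Udecay} for $p=\infty$. They are applied up to the initial line when $x\le1$, and on the rescaled cylinder $Q=[x/2,x]\times[z-\sqrt x,z+\sqrt x]$ when $x\ge1$.

The $L^1$ contraction, applied to translates, gives $\|U_z\|_1\le C$. The function $\omega=U_z$ solves the linear equation $\omega_x=U\omega_{zz}+3U_z\omega_z$. Let $2j+k\le5$. For $x\ge1$, the local estimates for this equation bound $x^{j+k/2}|\p_x^j\p_z^k\omega(x,z)|$ by $C$ times the mean of $|\omega|$ over $Q$. For $x\le1$, they bound $|\p_x^j\p_z^k\omega(x,z)|$ by
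\[
C\|\omega\|_{L^1((0,1)\times(z-1,z+1))}+C\|U_0'\|_{W^{7,1}(z-1,z+1)} .
\]
Integration in $z$ gives \eqref{Udecay} for $p=1$, and interpolation gives the other $p$.

Since $U_x=\frac12(U^2)_{zz}$, we have $(UK)_{zz}=2U_x+xU_{xx}=K_x$. For the lower bound we repeat the argument of \cite{AB}. The bounded function $P=U_{zz}$ solves
\[
P_x=UP_{zz}+4U_zP_z+3P^2,
\]
and so does $-1/(3x)$. By comparison, $P\ge-1/(3x)$. Thus $U_x=UP+U_z^2\ge-U/(3x)$.
\end{proof}

Integrating $\|U_x\|_1\le CX^{-1/2}$, we also get
\begin{equation}\label{UU0}
\|U-U_0\|_1\le CxX^{-1/2},\qquad \|U-U_0\|_2\le CX^{1/4}.
\end{equation}

\subsection{Function spaces and the ansatz}
Let $\cY$ be the space with norm $\|F\|_\cY^2=\iint_\Pi X^{1-\mu}|F|^2dzdx$. Let $\cX$ be the space of $q\in H^3_{loc}(\overline\Pi)$ with $q=q_x=0$ at $x=0$ and $\|q\|_\cX^2=\cE_1+\cE_2+\cE_3<\infty$, where
\[
\cE_1=\|X^{-2}q\|_\cY^2+\|X^{-1}\nabla q\|_\cY^2+\|X^{-\frac12}\nabla^2q\|_\cY^2,\qquad
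\cE_2=\|\nabla q_x\|_\cY^2,\qquad \cE_3=\|\nabla^3q\|_\cY^2 .
\]
For vector fields $b$ we use the norm
\[
[b]^2=\sup_{x\ge0}X^{\frac12-\mu}\|b\|_\infty^2+\int_0^\infty X^{-\frac12-\mu}\|b\|_\infty^2dx
+\|X^{-\frac12}\nabla b\|_\cY^2+\|b_x\|_\cY^2+\|\nabla^2b\|_\cY^2 .
\]
The Prandtl layer corresponds to the field $a^0=(0,1/U)$, which is not a gradient. The ansatz is a function with the right inflow data whose gradient is close to $a^0$.

Fix $\rho\in C_c^\infty(\R)$ with $\rho\ge0$ and $\int\rho=1$. Fix a smooth $\chi$ which equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. Set
\[
Y=x+\lambda,\quad Z=(\lambda^4+z^2)^{\frac12},\quad g=\frac1U-\frac1{U_0},\quad
\rho_Y=\frac1Y\rho\Big(\frac\cdot Y\Big),\quad \kappa_Y(z)=\mathbf 1_{z>0}-\int_{-\infty}^z\rho_Y .
\]
With convolution in $z$, define $\bar\eta=\eta_0+\eta_1+\eta_2+\eta_3$, where
\[
\eta_1=\kappa_Y*g,\qquad \eta_2=-x\chi(x/\lambda)\,\p_x\eta_1(0,z),\qquad \eta_3=x\chi(x/Z)\,S(z).
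\]
Since $g(0,\cdot)=0$, we have $\bar\eta(0,\cdot)=\eta_0$ and $\bar\eta_x(0,\cdot)=S$.

\begin{Lem}\label{lem-ansatz}
The field $\bar b=\nabla\bar\eta-a^0$ satisfies $[\bar b]\le C$. Furthermore,
\begin{equation}\label{ansatz}
\|\bar b-\nabla\eta_3\|_{H^1(\R_z)}\le C,\qquad |\nabla\eta_3|\le C(X+|z|)^{-\frac12},\qquad |\bar\eta-\eta_0|\le CX^{\frac12}.
\end{equation}
\end{Lem}

\begin{proof}
We have $\p_z\eta_1=g-\rho_Y*g$, so that
\[
\bar b=(\p_x\eta_1,\,-\rho_Y*g)+\nabla\eta_2+\nabla\eta_3 .
\]
Note that $1\le Y\le X$. By \eqref{Udecay} and \eqref{UU0}, $\|\p_x^jg\|_1\le CX^{-1/2}Y^{1-j}$ for $0\le j\le3$. Young's inequality gives, for these $j$ and for $p=2,\infty$,
\[
\|\p_x^j\eta_1\|_p\le CX^{-\frac12}Y^{1-j+\frac1p},\qquad \|\nabla^j(\rho_Y*g)\|_p\le CX^{-\frac12}Y^{-j+\frac1p}.
\]
The mixed derivatives of $\eta_1$ are controlled by $\p_z\p_x\eta_1=g_x-(\rho_Y*g)_x$, where $\|g_x\|_2\le CX^{-3/4}$ and $\|\nabla g_x\|_2\le CX^{-5/4}$.

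At $x=0$, the same identity and \eqref{Udecay} give $\|\p_z^k\p_x\eta_1(0,\cdot)\|_p\le C\lambda^{-1-k+1/p}$ for $k\le3$. Hence $\|\nabla^j\eta_2\|_p\le C\lambda^{-j+1/p}$ for $j\le3$. On the support of $\eta_2$ one has $X\le2\lambda^2$ and $Y\le2\lambda$.

On the support of $\eta_3$ one has $x\le Z$, so $Z$ is comparable to $X+|z|$. By \eqref{H2}, $|\eta_3|\le Cx^{1/2}$ and $|\nabla^j\eta_3|\le C(X+|z|)^{1/2-j}$ for $1\le j\le3$.

These bounds give \eqref{ansatz}, together with
\[
\|\bar b\|_\infty\le CX^{-\frac12},\qquad X^{-\frac12}\|\nabla\bar b\|_2+\|\bar b_x\|_2+\|\nabla^2\bar b\|_2\le C(XY)^{-\frac12}.
\]
Since $\int_0^\infty X^{-\mu}Y^{-1}dx\le1/\mu$, we conclude that $[\bar b]\le C$.
\end{proof}

\subsection{Main results}

\begin{Thm}[Global existence]\label{thm1}
Let $N\ge1$ and $0<\mu<\frac16$. There exist $\lambda_0,c_0,C>0$, depending only on $N$ and $\mu$, with the following property. If \eqref{H1} and \eqref{H2} hold with $\lambda\ge\lambda_0$, then \eqref{NS} with $\nu=1$ has a smooth solution on $\overline\Pi$ such that $(2N)^{-1}\le u\le2N$, $(u,v)\to(u_\pm,0)$ as $y\to\pm\infty$ for each $x$, and
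\begin{equation}\label{main-est}
\big|u(x,y)-U(x,\psi(x,y))\big|+|v(x,y)|\le C(x+\lambda^2)^{-\frac14+\frac\mu2}.
\end{equation}
Its streamlines satisfy $\|\eta-\bar\eta\|_\cX\le C$. It is the only solution with $\|\eta-\bar\eta\|_\cX\le c_0\lambda^{\frac12-\mu}$.
\end{Thm}

\begin{Cor}[Inviscid limit]\label{cor-inv}
Let $u^E$ have bounded variation on $\R$, with $\inf u^E>0$, and let $0<\mu<\frac16$. There exist $\lambda_0,C$, depending only on $u^E$ and $\mu$, such that for all $\nu>0$ and $\ell\ge\lambda_0\nu$, problem \eqref{NS} with inflow $(\rho_\ell*u^E,0)$ has a smooth solution satisfying
\[
\|\mathbf u(x,\cdot)-(u^E,0)\|_{L^2(\R_y)}\le C\nu^{-\frac\mu2}(\nu x+\ell^2)^{\frac{1+\mu}4},\qquad x\ge0 .
\]
For $\lambda_0\nu\le\ell\le\sqrt\nu$, the right side is $O(\nu^{(1-\mu)/4})$, locally uniformly in $x$.
\end{Cor}

\begin{Thm}[Third boundary condition]\label{thm2}
In Theorem \ref{thm1}, assume in addition that $u_0-u_\pm\in L^1(\R_\pm)$ and that the limits $\sigma_\pm=\lim_{y\to\pm\infty}|y|^{1/2}v_0(y)$ exist. Let $f$ be the unique solution of \eqref{Lock} for which the numbers \eqref{Vpm} satisfy
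\begin{equation}\label{third}
u_+V_++u_-V_-=\sqrt2\,(u_+\sigma_++u_-\sigma_-).
\end{equation}
Then, as $x\to\infty$, one has $x^{-1/2}\psi(x,\sqrt x\,\xi)\to f(\xi)$ locally uniformly in $\xi$, and
\[
\sup_{y\in\R}\big|u(x,y)-f'(y/\sqrt x)\big|\to0 .
\]
In particular, a parallel inflow selects the von K\'arm\'an-Ting condition \eqref{Ting}.
\end{Thm}

\begin{Cor}[Every position occurs]\label{cor-KA}
Let $u_0(y)=\hat u(y/\lambda)$ be as in the basic example, and let $f$ be any solution of \eqref{Lock}. If $\lambda$ is large enough, then for every $T\ge\lambda^2$ there is a smooth $v_0$, with $v_0=0$ for $|y|\le cT$ and $|v_0|\le CT^{-1/2}$, such that \eqref{NS} has a solution converging to $f$ as in Theorem \ref{thm2}. The threshold for $\lambda$ and the constants $c,C$ depend only on $\hat u$ and $f$.
\end{Cor}

\begin{Rem}
These results account for both sides of the controversy. Once the inflow is prescribed, the position is determined, and \eqref{Ting} holds whenever $v_0=o(|y|^{-1/2})$. But the position is not determined by $u_\pm$, nor by any bounded part of the inflow, in agreement with \cite{KA}. Note that the potential flow $\operatorname{Re}(x+iy)^{1/2}$ around the edge of a splitter plate $\{x<0,\ y=0\}$ has transverse velocity of exact order $|y|^{-1/2}$ on $x=0$.
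\end{Rem}

\begin{Rem}
The number $N$ is arbitrary, so neither the velocity ratio nor the total variation of $u_0$ has to be small. The results do not cover a stream at rest, or an exactly discontinuous inflow: the jumps must be spread over a fixed large multiple of the viscous length $\nu$.
\end{Rem}

\section{Proof of Theorem \ref{thm1}: global existence}

\subsection{The system for the perturbation}
We seek $\eta=\bar\eta+q$ with $q\in\cX$. Recall Hardy's inequality: for $\alpha>0$ and $\varphi(0)=0$,
\begin{equation}\label{Hardy}
\int_0^\infty X^{-\alpha-1}\varphi^2dx\le\frac4{\alpha^2}\int_0^\infty X^{1-\alpha}\varphi_x^2dx .
\end{equation}
Let $\cH$ be the Hilbert space of $\varphi\in H^1_{loc}(\overline\Pi)$ with $\varphi=0$ at $x=0$ and
\[
\|\varphi\|_\cH^2=\iint X^{\mu-1}|\nabla\varphi|^2<\infty .
\]
Cutting off first in $x$ and then in $z$, and using \eqref{Hardy}, one sees that $C_c^\infty(\Pi)$ is dense in $\cH$. In the same way, functions with bounded support are dense in $\cX$. A vector field $F\in\cY$ defines the element $\varphi\mapsto\iint F\cdot\nabla\varphi$ of $\cH'$. This element has norm at most $\|F\|_\cY$, and it vanishes if and only if $\dv F=0$.

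For $q\in\cX$ we have $\nabla q=0$ at $x=0$, and
\begin{align*}
\tfrac d{dx}\big(X^{-\mu}\|\nabla q\|_2^2\big)&\le2X^{-\mu}\|\nabla q\|_2\|\nabla q_x\|_2,\\
\tfrac d{dx}\big(X^{1-\mu}\|\nabla q_z\|_2^2\big)&\le X^{-\mu}\|\nabla q_z\|_2^2+2X^{1-\mu}\|\nabla q_x\|_2\|\nabla q_{zz}\|_2 .
\end{align*}
Integrating, and using $\|\nabla q\|_\infty^2\le C\|\nabla q\|_2\|\nabla q_z\|_2$, we obtain
\begin{equation}\label{embed}
\|\nabla q\|_2+X^{\frac12}\|\nabla q_z\|_2\le CX^{\frac\mu2}\|q\|_\cX,\qquad [\nabla q]\le C\|q\|_\cX .
\end{equation}

The principal part of the linearization of $\cF$ is $Lq=(L_1q,L_2q)$, where
\begin{equation}\label{L}
\begin{aligned}
L_1q&=Uq_{xx}-q_{xxx}-(U^2q_{xz})_z,\\
L_2q&=U\big\{(U^2q_z)_x-(U^3q_z)_{zz}\big\}-(U^2q_{xz})_x .
\end{aligned}
\end{equation}
By \eqref{Udecay}, $\|Lq\|_\cY\le C\|q\|_\cX$. Put $\e=\lambda^{\mu-\frac12}$, so that $|b|\le\e[b]$ in $\Pi$.

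\begin{Lem}\label{lem-F}
One has $\|\cF[a^0]\|_\cY\le C$, $\|D\cF[a^0]b\|_\cY\le C[b]$, and
\begin{equation}\label{F1}
\|D\cF[a^0]\nabla q-Lq\|_\cY\le C\lambda^{-1}\|q\|_\cX .
\end{equation}
If $\e[\tilde b]\le(2N)^{-1}$, then
\begin{equation}\label{F2}
\big\|\big(D\cF[a^0+\tilde b]-D\cF[a^0]\big)b\big\|_\cY\le C\e[\tilde b][b].
\end{equation}
\end{Lem}

\begin{proof}
At $a=a^0$ we have $\Omega=\Omega^0:=UU_z$, and $\Omega^0_z=U_x$ by \eqref{PME}. Hence $\cF[a^0]=(\Omega_x^0/U,0)$. The first bound follows from $\|\Omega_x^0\|_2\le CX^{-5/4}$.

In the direction $b=(b_1,b_2)$, the variations of $u,v,E,\Omega$ at $a^0$ are, respectively,
\[
-U^2b_2,\qquad Ub_1,\qquad -U^3b_2,\qquad \dot\Omega=-(U^3b_2)_z-(Ub_1)_x .
\]
Using $\Omega_z^0=U_x$ in both components, we find
\[
D\cF[a^0]b=\Big(U\p_xb_1+U^{-1}\dot\Omega_x+b_2\Omega^0_x,\ \ U(U^2b_2)_x+U\dot\Omega_z-b_1\Omega^0_x\Big).
\]
Comparison with \eqref{L} gives
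\[
|D\cF[a^0]\nabla q-Lq|\le CX^{-\frac12}\big(|\nabla q_x|+X^{-\frac12}|q_{zz}|+X^{-1}|\nabla q|\big),
\]
which proves \eqref{F1}.

For the other two bounds, note that $\cF[a]=A_1(a)a_x+A_2(a)\nabla^2a+A_3(a)(\nabla a,\nabla a)$, where the $A_i$ are smooth on $\{\tau>0\}$. Put
\[
\Gamma b=|b_x|+|\nabla^2b|+X^{-\frac12}|\nabla b|+\big(|U_x|+|\nabla^2U|+|\nabla U|^2\big)|b| .
\]
The last bracket has $L^2_z$ norm at most $CX^{-3/4}$, so $\|\Gamma b\|_\cY\le C[b]$. We have $|D\cF[a^0]b|\le C\,\Gamma b$ and, for $|\tilde b|\le(2N)^{-1}$,
\[
\big|\big(D\cF[a^0+\tilde b]-D\cF[a^0]\big)b\big|\le C\big(|\tilde b|\,\Gamma b+|b|\,\Gamma\tilde b+|\nabla\tilde b||\nabla b|+|b||\nabla\tilde b|^2\big).
\]
By the Cauchy-Schwarz inequality, \eqref{F2} thus follows from
\begin{equation}\label{L4}
\big\||\nabla b|^2\big\|_\cY\le C\e[b]^2 .
\end{equation}
For $b_z$, this is a consequence of $\|b_z\|_4^2\le C\|b\|_\infty\|b_{zz}\|_2$. For $b_x$, we use $H^1\subset L^4$ on the strips $\Pi_n=(n,n+1)\times\R$:
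\[
\iint X^{1-\mu}|b_x|^4\le C\sum_{n\ge0}(n+\lambda^2)^{1-\mu}\|b_x\|_{H^1(\Pi_n)}^4\le C\lambda^{2\mu-2}[b]^4 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
Define $\cL:\cX\to\cH'$ by $\langle\cL q,\varphi\rangle=\iint Lq\cdot\nabla\varphi$. The main step is the following result, proved in Sections \ref{sec-low}--\ref{sec-solv}.

\begin{Prop}[Linear problem]\label{prop-lin}
If $\lambda$ is large enough, depending on $N$ and $\mu$, then $\cL$ is an isomorphism and
\begin{equation}\label{apriori}
\|q\|_\cX\le C\|\cL q\|_{\cH'} .
\end{equation}
\end{Prop}

\begin{proof}[Proof of Theorem \ref{thm1}]
Problem \eqref{eq-eta} for $\eta=\bar\eta+q$ is the fixed point equation
\[
q=\mathcal Tq:=\cL^{-1}\big(Lq-\cF[a^0+\bar b+\nabla q]\big).
\]
On the ball $\|q\|_\cX\le c_0/\e$ we have $\e[\bar b+\nabla q]\le C(\e+c_0)$, by Lemma \ref{lem-ansatz} and \eqref{embed}. For small $c_0$ and large $\lambda$, Lemma \ref{lem-F} shows that $\|\mathcal T0\|_\cX\le C$. It also shows that $\mathcal T$ has Lipschitz constant at most $C(\lambda^{-1}+\e+c_0)\le\frac12$ on this ball. After increasing $\lambda_0$, the map $\mathcal T$ is therefore a contraction of the ball into itself. Its unique fixed point satisfies $\|q\|_\cX\le2\|\mathcal T0\|_\cX\le C$.

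For $b=\nabla\eta-a^0=\bar b+\nabla q$ we obtain
\begin{equation}\label{b}
[b]\le C,\qquad \|b-\nabla\eta_3\|_{H^1(\R_z)}\le CX^{\frac\mu2}.
\end{equation}
In particular $|b|\le CX^{-1/4+\mu/2}\le(2N)^{-1}$. So Lemma \ref{lem-vM} applies, and the bounds on $u$ and \eqref{main-est} hold. For fixed $x$, both $b$ and $U-U_0$ tend to zero as $|z|\to\infty$. This gives the limits as $y\to\pm\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-inv}]
After rescaling to $\nu=1$, \eqref{H1} holds with $\lambda=\ell/\nu$ and with $N$ depending only on $u^E$. Here $S=0$ and $\eta_3=0$. By \eqref{UU0} and \eqref{b},
\[
\|u-U_0\|_2+\|v\|_2\le CX^{\frac14}.
\]
By \eqref{embed}, $\|q\|_2\le CxX^{\mu/2}$ and $\|q_z\|_2\le CX^{\mu/2}$. With \eqref{ansatz}, this gives $\delta:=\|\eta-\eta_0\|_\infty\le CX^{(1+\mu)/2}$. Now $U_0(\psi(x,y))=u_0(y')$ for some $y'$ with $|y'-y|\le\delta$. Hence
\[
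\int_\R|U_0(\psi(x,y))-u_0(y)|^2dy\le2N\delta\|u_0'\|_{L^1}\le CX^{\frac{1+\mu}2}.
\]
The mollification error is at most $C\lambda^{1/2}$ in $L^2$. So the total error is at most $CX^{(1+\mu)/4}$. In the original variables, the $L^2$ norm gains a factor $\nu^{1/2}$ and $X$ becomes $(\nu x+\ell^2)/\nu^2$.
\end{proof}

\subsection{The weighted energy estimate}\label{sec-low}
In this subsection and the next we may assume, by density, that $q\in\cX$ has bounded support.

\begin{Lem}\label{lem-low}
For all $\lambda\ge1$, one has $\cE_1\le C\|\cL q\|_{\cH'}\|q\|_\cX+C\lambda^{-\frac12}\|q\|_\cX^2$.
\end{Lem}

\begin{proof}
\textbf{Step 1. The multiplier.}
Put $w=X^{-\mu}$ and $M=U/K$. We wish to multiply $Lq$ by $((wq)_x,wMq_z)$. This is not a gradient, but it is close to one. Since $M-1=-xU_x/K$, Lemma \ref{lem-U} gives
\[
|M|+X|M_x|\le C,\qquad \|M-1\|_2+X\|M_x\|_2\le CX^{\frac14}.
\]
Define
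\[
r(x,z)=\int_{-\infty}^ze^{-(z-z')/X}\big((M-1)q_z\big)(x,z')\,dz',\qquad \varphi=w(q+r).
\]
Then $\varphi=0$ at $x=0$, and $r_z=(M-1)q_z-r/X$. Hence
\[
\nabla\varphi=\big((wq)_x,\,wMq_z\big)+\mathbf e,\qquad \mathbf e=\big((wr)_x,\,-wr/X\big).
\]
The kernel $e^{-z/X}\mathbf 1_{z>0}$ has $L^2$ norm at most $X^{1/2}$, and its $x$-derivative has $L^2$ norm at most $X^{-1/2}$. By the Young and Cauchy-Schwarz inequalities,
\[
X^{-1}\|r\|_2+\|r_x\|_2\le CX^{\frac34}\big(\|q_{xz}\|_2+X^{-1}\|q_z\|_2\big).
\]
It follows that
\[
\iint X^{\mu-1}|\mathbf e|^2\le C\iint X^{\frac12-\mu}\big(q_{xz}^2+X^{-2}q_z^2\big)\le C\lambda^{-1}\|q\|_\cX^2 .
\]
Thus $\|\varphi\|_\cH\le C\|q\|_\cX$, and
\begin{equation}\label{low1}
I_1+I_2:=\iint L_1q\,(wq)_x+\iint L_2q\,wMq_z\le C\|\cL q\|_{\cH'}\|q\|_\cX+C\lambda^{-\frac12}\|q\|_\cX^2 .
\end{equation}

\textbf{Step 2. Estimate on $I_1$.}
Since $(wq)_x=0$ at $x=0$, integration by parts gives
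\[
I_1=\iint U_0\,q_{xx}(wq)_x+\iint(U-U_0)q_{xx}(wq)_x+\iint\big(q_{xx}(wq)_{xx}+U^2q_{xz}(wq)_{xz}\big).
\]
We have $|\nabla(wq)_x|\le Cw(|\nabla q_x|+X^{-1}|\nabla q|+X^{-2}|q|)$ and $w\le\lambda^{-2}X^{1-\mu}$. So the last integral is bounded in absolute value by $C\lambda^{-2}\|q\|_\cX^2$.

Write $\|q\|_\cX^2=\int_0^\infty n(x)^2dx$, where $n^2$ is the sum of the $z$-integrals in the norm. Then
\[
\|q_{xx}\|_2\le X^{\frac{\mu-1}2}n,\qquad \|(wq)_x\|_2\le CX^{\frac{1-\mu}2}n,\qquad \|(wq)_{xz}\|_2\le CX^{-\frac{1+\mu}2}n .
\]
Hence $\|(wq)_x\|_\infty\le CX^{-\mu/2}n$. By \eqref{UU0}, the second integral is bounded in absolute value by $C\int X^{-1/4}n^2dx\le C\lambda^{-1/2}\|q\|_\cX^2$.

As $U_0$ does not depend on $x$, the first integral equals
\[
\iint U_0\Big(-\frac32w'q_x^2+\frac12w'''q^2\Big)
=\frac\mu2\iint U_0\Big(3X^{-1-\mu}q_x^2-(1+\mu)(2+\mu)X^{-3-\mu}q^2\Big).
\]
We apply \eqref{Hardy} with $\alpha=2+\mu$ for each $z$. Since $3-\frac{4(1+\mu)}{2+\mu}=\frac{2-\mu}{2+\mu}>0$, we obtain
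\begin{equation}\label{low2}
I_1\ge c\iint X^{-1-\mu}q_x^2-C\lambda^{-\frac12}\|q\|_\cX^2 .
\end{equation}

\textbf{Step 3. Estimate on $I_2$.}
Put $\theta=UMq_z$, so that $U^2q_z=K\theta$. The equation $K_x=(UK)_{zz}$ gives the identity
\[
\big\{(K\theta)_x-(UK\theta)_{zz}\big\}\theta=\tfrac12(K\theta^2)_x+UK\theta_z^2-\tfrac12(UK\theta^2)_{zz}.
\]
Since $\theta=0$ at $x=0$,
\[
I_2=\frac\mu2\iint X^{-1-\mu}K\theta^2+\iint X^{-\mu}UK\theta_z^2+\iint U^2q_{xz}(wMq_z)_x .
\]
The last integral is bounded in absolute value by $C\lambda^{-2}\|q\|_\cX^2$. By Lemma \ref{lem-U}, we have $K\ge c$, $|q_z|\le C|\theta|$ and $|q_{zz}|\le C(|\theta_z|+X^{-1/2}|\theta|)$. Therefore
\begin{equation}\label{low3}
I_2\ge c\iint\big(X^{-1-\mu}q_z^2+X^{-\mu}q_{zz}^2\big)-C\lambda^{-2}\|q\|_\cX^2 .
\end{equation}

We combine \eqref{low1}--\eqref{low3}. The remaining terms of $\cE_1$ are controlled by \eqref{Hardy} and by $\iint X^{-\mu}|\nabla q_x|^2\le\lambda^{-2}\cE_2$.
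\end{proof}

\subsection{Higher order estimates}

\begin{Lem}\label{lem-high}
For all $\lambda\ge1$, one has $\|q\|_\cX^2\le C\big(\|\cL q\|_{\cH'}^2+\cE_1\big)$.
\end{Lem}

\begin{proof}
\textbf{Step 1. Estimate on $\cE_2$.}
Put $W=X^{1-\mu}$. Then $Wq_x\in\cH$, with norm at most $C\|q\|_\cX$. We have
\begin{align*}
\nabla(Wq_x)&=W\nabla q_x+O(WX^{-1}|q_x|),\\
L_2q&=U^3q_{xz}-U^2q_{xxz}-(U^4q_{zz})_z+O\big(X^{-\frac12}|\nabla^2q|+X^{-1}|\nabla q|\big).
\end{align*}
Up to an error bounded by $C\cE_1^{1/2}\|q\|_\cX$, the pairing $\langle\cL q,Wq_x\rangle$ therefore equals
\[
\iint W(Uq_{xx}^2+U^3q_{xz}^2)-\iint Wq_{xxx}q_{xx}-\iint W(U^2q_{xz}q_{xx})_z-\iint W(U^4q_{zz})_zq_{xz}.
\]
The third term vanishes. Since $W'>0$, and $q_{zz}=0$ at $x=0$, the second and fourth terms satisfy
\begin{gather*}
-\iint Wq_{xxx}q_{xx}=\frac12\int_{x=0}Wq_{xx}^2dz+\frac12\iint W'q_{xx}^2\ge0,\\
-\iint W(U^4q_{zz})_zq_{xz}=-\frac12\iint(WU^4)_xq_{zz}^2\ge-C\cE_1 .
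\end{gather*}
Consequently,
\begin{equation}\label{high1}
\cE_2\le C\big(\|\cL q\|_{\cH'}+\cE_1^{\frac12}\big)\|q\|_\cX .
\end{equation}

\textbf{Step 2. Estimate on $\cE_3$.}
By the Riesz theorem, $\dv Lq=\dv F$ for some $F$ with $\|F\|_\cY=\|\cL q\|_{\cH'}$. Moving the terms of order at most two to the right, we get
\[
\dv\big(q_{xxx}+U^2q_{xzz},\ U^2q_{xxz}+U^4q_{zzz}\big)=\dv\tilde F,\qquad
\|\tilde F\|_\cY^2\le C\big(\|F\|_\cY^2+\cE_1+\cE_2\big).
\]
The principal symbol is $(k_1^2+U^2k_2^2)^2$, and $q$ has zero Dirichlet data.

Cover $\Pi$ by discs, and by half-discs centered on $x=0$, each of radius $d$ comparable to the values of $X^{1/2}$ on it. We choose them so that the doubled sets lie in $\Pi$ and have bounded overlap. After rescaling such a set $B$ to unit size, $U$ is bounded in $C^3(2B)$, by \eqref{Udecay}. The interior and boundary $H^3$ estimates for the Dirichlet problem with right side in divergence form \cite[Section 15]{ADN} give
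\[
\|\nabla^3q\|_{L^2(B)}\le C\big(\|\tilde F\|_{L^2(2B)}+d^{-1}\|\nabla^2q\|_{L^2(2B)}+d^{-2}\|\nabla q\|_{L^2(2B)}\big).
\]
Here the term of order zero has been removed by Poincar\'e's inequality, after subtracting the mean of $q$ if $B$ is a disc. Summation with the weight $W$ yields
\begin{equation}\label{high2}
\cE_3\le C\big(\|\cL q\|_{\cH'}^2+\cE_1+\cE_2\big).
\end{equation}
The lemma follows from \eqref{high1}, \eqref{high2} and Young's inequality.
\end{proof}

\subsection{Solvability of the linear problem}\label{sec-solv}

\begin{proof}[Proof of Proposition \ref{prop-lin}]
Lemmas \ref{lem-low} and \ref{lem-high} give \eqref{apriori} for large $\lambda$. Surjectivity follows by the method of continuity. For $0\le t\le1$, let $U^t$ solve \eqref{PME} with data $1-t+tU_0$, and let $\cL^t$ be the corresponding operator. These data satisfy \eqref{U0}, so \eqref{apriori} holds uniformly in $t$.

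We first check that $\cL^t$ is continuous in $t$. Put $\alpha=1+N^2|t-t'|$. The function $\alpha U^t(\alpha x,z)$ solves the equation in \eqref{PME} and dominates $U^{t'}$ at $x=0$. By comparison and $|xU^t_x|\le C$, and then by symmetry, $|U^t-U^{t'}|\le C|t-t'|$. Interpolation with \eqref{Udecay} gives
\[
\sup_\Pi X^{\frac k2}|\p_z^k(U^t-U^{t'})|\le C|t-t'|^{1-\frac k3},\qquad k=0,1,2 .
\]
Since $U_x=UU_{zz}+U_z^2$, this controls all coefficients in \eqref{L}. So $t\mapsto\cL^t$ is continuous in the operator norm.

It remains to show that $\cL^0$, whose range is closed, is onto. For $t=0$ we have $U=1$ and $Lq=\nabla(q_x-\Delta q)$. Let $\phi$ be a function whose Fourier transform in $z$ belongs to $C_c^\infty((0,\infty)\times(\R\setminus\{0\}))$. The equation $\dv Lq=\phi$ becomes
\[
(\p_x^2-k^2)(\p_x-\p_x^2+k^2)\hat q=\hat\phi .
\]
For $k\ne0$ it has two positive characteristic roots, and the two distinct negative roots $-|k|$ and $\frac12(1-\sqrt{1+4k^2})$. Hence it has a unique decaying solution with $\hat q=\hat q_x=0$ at $x=0$, and this solution is smooth in $k$. The function $q$ decays exponentially in $x$ and rapidly in $z$, so $q\in\cX$. If $\varphi\in\cH$ annihilates the range of $\cL^0$, then $\iint\phi\varphi=0$ for all such $\phi$. By \eqref{Hardy}, $\varphi$ is square integrable on each strip $(0,n)\times\R$. Therefore $\varphi=0$.
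\end{proof}

\section{Proof of Theorem \ref{thm2}: the third boundary condition}

In this section the solution is fixed, and constants may depend on it.

\subsection{The self-similar profile}
Put $\bar U(z)=u_\pm$ for $\pm z>0$. The solution of the equation in \eqref{PME} with data $\bar U$ is self-similar, $U^*(x,z)=U_*(z/\sqrt x)$, where
\[
(U_*U_*')'+\tfrac12\zeta U_*'=0,\qquad U_*(\pm\infty)=u_\pm ;
\]
see \cite{DP}. The function $U_*U_*'$ is a constant multiple of $\exp(-\int_0^\zeta\frac{t\,dt}{2U_*(t)})$. So $U_*$ is monotone and reaches its limits at a Gaussian rate.

For a solution of \eqref{Lock}, $f''$ does not change sign, and hence $f'>0$. The substitution $f'=U_*(f)$ turns \eqref{Lock} into the problem above. The solutions of \eqref{Lock} are therefore given by
\begin{equation}\label{finv}
f^{-1}(\zeta)=\xi_0+\frac\zeta{\bar U(\zeta)}+m(\zeta),\qquad m(\zeta)=\int_0^\zeta\Big(\frac1{U_*}-\frac1{\bar U}\Big),\qquad \xi_0\in\R .
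\end{equation}
The function $m$ is bounded and has limits $m_\pm$ at $\pm\infty$. By \eqref{Vpm}, $V_\pm=\frac12u_\pm(\xi_0+m_\pm)$. Thus \eqref{third} is equivalent to
\begin{equation}\label{xi0}
\tfrac12\big\{u_+^2(\xi_0+m_+)+u_-^2(\xi_0+m_-)\big\}=\sqrt2\,(u_+\sigma_++u_-\sigma_-),
\end{equation}
which determines $\xi_0$ uniquely.

By assumption $U_0-\bar U\in L^1(\R)$. The $L^1$ contraction and the bound $|U_z|+|U^*_z|\le Cx^{-1/2}$ give
\begin{equation}\label{UUs}
\|U-U^*\|_1\le C,\qquad \|U-U^*\|_\infty\le Cx^{-\frac14},\qquad \|U-\bar U\|_2\le CX^{\frac14}.
\end{equation}
We integrate $\eta_z-\eta_0'=1/U-1/U_0+b_2$ from $0$ to $z$. By \eqref{ansatz}, \eqref{b} and \eqref{UUs}, for $x\ge1$,
\begin{equation}\label{shape}
\eta(x,z)-\eta_0(z)=\eta(x,0)+\sqrt x\,m(z/\sqrt x)+O\big(1+x^{\frac\mu2}|z|^{\frac12}\big).
\end{equation}
It remains to find the dividing streamline $\eta(x,0)$, up to $o(\sqrt x)$.

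\subsection{The duality argument}
We use the coordinate $\ty=z/\bar U(z)$ and the Poisson kernel $P_t(\ty)=\frac t{\pi(t^2+\ty^2)}$. Functions of $z$ are also regarded as functions of $\ty$.

\begin{Lem}\label{lem-dual}
Let $h=R^{5/6}$. As $R\to\infty$,
\[
\int_\R\bar U^2\big(\eta(R,\cdot)-\eta_0\big)P_h\,d\ty=\sqrt{2R}\,(u_+\sigma_++u_-\sigma_-)+o(\sqrt R).
\]
\end{Lem}

\begin{proof}
\textbf{Step 1. The test function.}
Let $R\ge\lambda^2$, $\Lambda=R/h=R^{1/6}$ and $D=x+R$. Note that $D\ge X$. Define
\[
\Phi(x,\ty)=\frac1{2\pi}\int_0^R\log\frac{|h+x+t+i\ty|}{\big|h+|x-t|+i\ty\big|}\,dt .
\]
This function is even in $\ty$ and vanishes at $x=0$. The logarithm is harmonic in $(x,\ty)$ for $x\ne t$, and its $x$-derivative jumps by $-2\pi P_h$ at $x=t$. Therefore
\begin{equation}\label{Phi}
-\Phi_{xx}-\Phi_{\ty\ty}=\mathbf 1_{x<R}\,P_h(\ty),\qquad \Phi_x(0,\cdot)=\int_0^RP_{h+t}\,dt .
\end{equation}
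Put $\varphi(x,z)=\Phi(x,z/\bar U(z))$. Since $h+|x-t|\ge D/(2\Lambda)$ for $0\le t\le R$,
\begin{equation}\label{phi}
|\nabla\varphi|\le\frac{C\Lambda R}{D+|z|},\qquad |\varphi_z|\le\frac{C\Lambda^2R\,|z|}{D^2}.
\end{equation}
In particular $\varphi\in\cH$, and so $\iint\cF[\nabla\eta]\cdot\nabla\varphi=0$.

\textbf{Step 2. Freezing the coefficients.}
For $a=(s,\tau)=\nabla\eta$ we have $\tau_x=s_z$. Then \eqref{F} takes the form
\[
\cF=G(a)\big(u^2\nabla s+\nabla\Omega\big),\qquad G(a)=\begin{pmatrix}\tau&-s\\-s&(1+s^2)u\end{pmatrix}.
\]
Let $\bar\cF=\operatorname{diag}(1/\bar U,\bar U)\,(\bar U^2\nabla s+\nabla\Omega)$. We claim that
\begin{equation}\label{freeze}
\iint\bar\cF\cdot\nabla\varphi=o(\sqrt R).
\end{equation}
We have $\nabla s=a_x=(0,-U_x/U^2)+b_x$. In the notation of Lemma \ref{lem-F},
\[
|\nabla\Omega-(0,U_x)|\le C\big(|\Omega_x^0|+\Gamma b+|\nabla b|^2\big).
\]
Thus $J=|b_x|+|\nabla\Omega-(0,U_x)|$ belongs to $\cY$, by \eqref{L4} and \eqref{b}. Since $G(a^0)$ is diagonal,
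\[
|(\cF-\bar\cF)\cdot\nabla\varphi|\le C\big(|U-\bar U|+|b|\big)J|\nabla\varphi|+C|U_x||b||\nabla\varphi|+C|U_x||U-\bar U||\varphi_z| .
\]
Denote the integrals of the three terms over $\Pi$ by $J_1,J_2,J_3$. We have
\[
\int_\R(X+|z|)^{-1}(D+|z|)^{-2}dz\le CD^{-2}\log(2+D).
\]
Together with \eqref{ansatz}, \eqref{b}, \eqref{UUs} and \eqref{phi}, this gives
\[
\big\||b||\nabla\varphi|\big\|_2\le C\Lambda RD^{\frac\mu2-1},\qquad \big\||U-\bar U||\nabla\varphi|\big\|_2\le C\Lambda RD^{-\frac34}.
\]
Hence
\[
J_1+J_2\le C\Lambda R\Big(\int_0^\infty X^{\mu-1}D^{-\frac32}dx\Big)^{\frac12}+C\Lambda R\int_0^\infty X^{-\frac34}D^{\frac\mu2-1}dx\le C\Lambda R^{\frac14+\frac\mu2}.
\]
In $J_3$ we split $U-\bar U=(U-U^*)+(U^*-\bar U)$. We use the first bound in \eqref{phi} for the first part, and the second bound for the second part. Since $\int|z||U^*-\bar U|dz\le Cx$,
\[
J_3\le C\int_0^\infty X^{-1}\big(\Lambda RD^{-1}+\Lambda^2R\,xD^{-2}\big)dx\le C(\Lambda\log R+\Lambda^2).
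\]
As $\Lambda=R^{1/6}$ and $\mu<\frac16$, the claim \eqref{freeze} follows.

\textbf{Step 3. Green's formula.}
Put $\Theta=\bar U^2s+\Omega$. The integral in \eqref{freeze} is the sum of the integrals of $\Theta_x\Phi_x+\Theta_{\ty}\Phi_{\ty}$, with respect to $d\ty\,dx$, over the two quadrants $\pm\ty>0$. We have $|\Omega-\Omega^0|\le C(|\nabla b|+|\nabla U||b|)$. Hence
\begin{equation}\label{Om}
|s|\le CX^{-\frac14+\frac\mu2},\qquad \|\Omega^0\|_1\le C,\qquad \iint X^{-\mu}|\Omega-\Omega^0|^2\le C .
\end{equation}
We integrate by parts in each quadrant. The line $\ty=0$ contributes nothing, because $\Phi_{\ty}=0$ there. There is no contribution from infinity either. Indeed, by \eqref{phi}, a cutoff at radius $T$ produces an error bounded by $C_R$ times the mean of $|\Theta|$ over the half-disc of radius $T$. This mean tends to zero by \eqref{Om}. From \eqref{Phi} and \eqref{freeze} we get
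\begin{equation}\label{Green}
\int_0^R\!\!\int_\R\Theta P_h\,d\ty\,dx=\int_\R\Theta(0,\cdot)\,\Phi_x(0,\cdot)\,d\ty+o(\sqrt R).
\end{equation}

We next discard $\Omega$ on both sides. By \eqref{Om},
\[
\int_0^R\!\!\int_\R|\Omega|P_h\,d\ty\,dx\le CRh^{-1}+Ch^{-\frac12}R^{\frac{1+\mu}2}=o(\sqrt R).
\]
Since $\Omega\in H^1((0,1)\times\R)$, its trace at $x=0$ is a fixed function in $L^2(\R)$. By \eqref{Phi}, $R^{-1/2}\Phi_x(0,\cdot)$ is bounded in $L^2$ and tends to zero uniformly. It therefore tends to zero weakly in $L^2$, and $\int\Omega(0,\cdot)\Phi_x(0,\cdot)\,d\ty=o(\sqrt R)$. As $s=\eta_x$, formula \eqref{Green} becomes
\[
\int_\R\bar U^2\big(\eta(R,\cdot)-\eta_0\big)P_h\,d\ty=\int_h^{h+R}\!\!\int_\R\bar U^2S\,P_t\,d\ty\,dt+o(\sqrt R).
\]
Finally, $|\ty|^{1/2}\bar U^2S$ is bounded and tends to $u_\pm\sigma_\pm$ as $\ty\to\pm\infty$. Also $\int_0^\infty\ty^{-1/2}P_t\,d\ty=(2t)^{-1/2}$. So the inner integral on the right equals $(2t)^{-1/2}(u_+\sigma_++u_-\sigma_-+o(1))$ as $t\to\infty$. Integration in $t$ proves the lemma.
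\end{proof}

\subsection{The position of the layer}

\begin{proof}[Proof of Theorem \ref{thm2}]
We insert \eqref{shape}, with $x=R$, into Lemma \ref{lem-dual}. The remainder in \eqref{shape} contributes $O(R^{\mu/2}h^{1/2})$, which is $o(\sqrt R)$ because $\mu<\frac16$. Since $h/\sqrt R\to\infty$,
\[
\int_\R\bar U^2m(z/\sqrt R)\,P_h\,d\ty\to\tfrac12(u_+^2m_++u_-^2m_-),\qquad
\int_\R\bar U^2P_h\,d\ty=\tfrac12(u_+^2+u_-^2).
\]
It follows that $\eta(R,0)/\sqrt R$ converges to the number $\xi_0$ defined by \eqref{xi0}.

We have $\eta_0(z)=z/\bar U(z)+O(1)$. By \eqref{finv} and \eqref{shape},
\[
x^{-\frac12}\eta(x,\sqrt x\,\zeta)\to f^{-1}(\zeta)
\]
locally uniformly in $\zeta$. These functions are increasing in $\zeta$, so their inverses $x^{-1/2}\psi(x,\sqrt x\,\xi)$ converge locally uniformly to $f(\xi)$.

By \eqref{main-est} and \eqref{UUs}, $u=U_*(\psi/\sqrt x)+o(1)$ uniformly in $y$. The functions $\xi\mapsto U_*(x^{-1/2}\psi(x,\sqrt x\,\xi))$ are monotone, have the limits $u_\pm$, and converge locally uniformly to $U_*(f)=f'$. Hence they converge uniformly on $\R$.
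\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-KA}]
Take $S(z)=\sigma\,(1-\chi(|z|/T))\,|z|^{-1/2}$ with $\sigma\in\R$. Then $\sigma_\pm=\sigma\sqrt{u_\pm}$, and we choose $\sigma$ so that the given $f$ satisfies \eqref{third}. For $T\ge\lambda^2$, conditions \eqref{H1} and \eqref{H2} hold with $N$ depending only on $\hat u$ and $\sigma$. Theorems \ref{thm1} and \ref{thm2} give the result.
\end{proof}

\end{document}
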